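# The convergence Newton polygon and the sixth Painlevé equation: non-solvable transcendents are Picard solutions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be an odd prime and $\theta\in\mathbb Z_p^4$. Consider the part of the Berkovich phase space of the sixth Painlevé equation $P_{VI}(\theta)$ on which the associated Fuchsian equation does not have maximal radii of convergence. We prove that it is isomorphic, with its foliation, to an open subset of the universal vector extension of the Legendre curve modulo sign. In particular it does not depend on $\theta$. We deduce the $p$-adic radius of the Painlevé transcendents over ordinary residue disks, and a non-linear characterization of the corresponding $G$-connections.

## Introduction

The radii of convergence of a $p$-adic differential equation on a curve are continuous and are controlled by a locally finite graph [Pul15], [PP15], [Ked15]. When they are separated, the equation decomposes [PP13]. These theorems were conceived as tools for a global classification with no hypothesis on the size of the radii.

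Such a classification has to describe moduli. The first irreducible Fuchsian equations having moduli are those of rank two with four singular points $0,1,t,\infty$. When the exponents $\theta$ are fixed and $t$ varies, they form a threefold $\mathcal M_\theta$. It is foliated by the isomonodromic deformations, which are the solutions of $P_{VI}(\theta)$.

Over $\mathbb C$ one case is elementary. Let $\pi:E_t\to\mathbb P^1$ be the Legendre curve, and let $P$ be the moduli space of pairs $(t,L)$, where $L$ is a line bundle with connection on $E_t$. The map $L\mapsto\pi_*L$ relates $P/\pm1$ to $\mathcal M_\theta$ for $\theta=(\frac12,\frac12,\frac12,\frac12)$. The leaves of $P$ are Picard's solutions, which are expressed by elliptic functions and periods [Hit95], [Man98]. Up to symmetries, this is the only value of $\theta$ for which the complex foliation is transversely affine [CL09].

We show that over a $p$-adic field the elementary case governs all the others. For a point $M$ of $\mathcal M_\theta^{\rm an}$, let $\mathcal R(M)\le1$ be its smallest normalized radius of convergence along the tree spanned by $0,1,t,\infty$. Put $\mathcal R(L)=\mathcal R(\pi_*L)$. The superscript "ns", for non-solvable, denotes the locus $\mathcal R<1$.

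**Theorem 1** (cf. Theorem 2.1). *Let $p$ be odd and $\theta\in\mathbb Z_p^4$. There is a canonical isomorphism of Berkovich spaces over the $t$-line*
$$\Phi_\theta:\;P^{\rm ns}/\pm1\;\xrightarrow{\ \sim\ }\;\mathcal M_\theta^{\rm ns}$$
*which preserves $\mathcal R$ and carries Picard's solutions to the solutions of $P_{VI}(\theta)$.*

The radii may be arbitrarily close to $1$. The curve $E_t$ may have ordinary, supersingular or bad reduction, and no Liouville condition is imposed on $\theta$.

Theorem 1 allows us to compute a non-linear radius of convergence. Assume that $M$ lies over $t_0$, with $|t_0|=|t_0-1|=1$. Let $\varrho(M)\le1$ be the radius of the largest disk around $t_0$ over which its isomonodromic deformation exists.

**Theorem 2** (cf. Theorem 2.2). *If $E_{t_0}$ is ordinary, then $\varrho(M)=\mathcal R(M)$. In all cases $\varrho(M)=1$ if and only if $\mathcal R(M)=1$.*

**Corollary 3** (cf. Corollary 6.3). *Let $\theta\in\mathbb Q^4$, and let $M$ be defined over a number field. Then $M$ is a $G$-connection if and only if its Painlevé transcendent satisfies Bombieri's condition $\prod_v\varrho_v(M)>0$.*

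The proof of Theorem 1 has three steps.

1. Harmonicity and integrality of the slopes leave only one possible shape for the convergence polygon of a non-solvable $M$. This shape singles out four closed disks.
2. Outside these disks, the decomposition of $\operatorname{ad}M$ by its radii shows that $M$ is a direct image from $E_t$.
3. Around each disk, $M$ is a Bessel equation. Bessel equations with parameter in $\mathbb Z_p$ are all isomorphic outside a disk, so one can be cut out and replaced by another.

**Remark 4.** The results are limited to rank two, four singular points and odd $p$, so their scope is much narrower than that of the finiteness theorem on which they rest. They do not describe the solvable locus. In particular they say nothing on Dwork's conjecture that exponents of equations over $\overline{\mathbb Q}$ are non-Liouville. Related work is discussed in Section 7.

## 1. Notations

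The prime $p$ is odd, $K$ is a complete algebraically closed extension of $\mathbb Q_p$, and $\omega=|p|^{1/(p-1)}$. The letter $\Omega$ denotes a complete algebraically closed extension of $K$. We write $\mathcal E(f)$ for the rank one equation with solution $f$, and $\operatorname{ad}M$ for the trace-free endomorphisms of $M$.

### 1.1. Radii

Let $X$ be the complement in $\mathbb P^{1,\rm an}_\Omega$ of finitely many disjoint points or closed disks, at least two in number. Let $\Gamma_X$ be its skeleton, and $N(\xi)$ the valence of a point $\xi\in\Gamma_X$.

For an equation $M$ of rank $r$ on $X$, we denote by $\mathcal R_1\le\dots\le\mathcal R_r\le1$ the normalized radii of [Pul15], and we set $H_i=\mathcal R_1\cdots\mathcal R_i$. The logarithmic slope in a direction $b$ is written $\partial_b$. The radii are insensitive to extension of $\Omega$.

At $\xi\in\Gamma_X$ the radii are spectral. They are those of the Jordan–Hölder factors of $M\otimes\mathscr H(\xi)$, and they are invariant under duality. If $\xi$ has radius $\rho$, then $\mathcal R_1=\omega/(\rho\,|\nabla|_{\rm sp})$. We call $M$ *solvable* at $\xi$ if $\mathcal R_1(\xi,M)=1$.

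Since $p$ is odd, every unit on a disk is a square. Hence a rank one equation and its tensor square have the same radii. Likewise, étale double covers of a disk split, so pull-back by an étale double cover preserves the radii.

**Theorem 1.1** ([Pul15, Thm. 3.3.4, Props. 2.4.4 and 6.1.1]).

1. *The radii are continuous. On each edge of $\Gamma_X$ the function $\log H_r$ is concave and piecewise affine, with integer slopes.*
2. *Let $\xi\in\Gamma_X$. Assume that $\mathcal R_1(\xi)=\dots=\mathcal R_i(\xi)<1$, and that $i=r$ or $\mathcal R_i(\xi)<\mathcal R_{i+1}(\xi)$. Then*
$$\sum_b\partial_bH_i(\xi)=i\,(N(\xi)-2).$$
*If $b$ enters a disk $D$ of $X-\Gamma_X$, then $\partial_bH_i(\xi)\ge0$. In case of equality, $\mathcal R_1,\dots,\mathcal R_i$ are constant on $D$ and, if $i<r$, one has $\mathcal R_{i+1}\ge\mathcal R_{i+1}(\xi)$ on $D$.*

**Theorem 1.2** ([PP13, Thm. 1]). *If $\mathcal R_{r-1}<\mathcal R_r$ at every point of $X$, then $M$ has a sub-equation of rank one whose radius is $\mathcal R_r$.*

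The next statement is the case of irregularity one in the classification of solvable rank one equations over the Robba ring.

**Theorem 1.3** ([Pul07]). *Let $\rho_0\in|\Omega^\times|$, and let $L$ be a free rank one equation on $\rho_0<|z|<\rho_1$ whose radius at $|z|=\rho$ is $\rho_0/\rho$. After decreasing $\rho_1$, one has $L\cong\mathcal E(z^\gamma e^{cz})$ with $\gamma\in\mathbb Z_p$ and $|c|=\omega/\rho_0$.*

### 1.2. Classical facts

We use the following results on a differential module at the Gauss point [Ked10, Chapters 6, 9 and 10].

* *Young.* For a monic operator, the radii smaller than $\omega$ are the numbers $\omega/\mu$, where $\mu>1$ runs through the absolute values of the roots of the associated polynomial.
* *Frobenius antecedent.* If $\mathcal R_1>\omega$, the module is the pull-back by $x\mapsto x^p$ of a unique module with $\mathcal R_1>\omega^p$. The radii of the latter are the $\mathcal R_i^p$.
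* *Rationality.* The radii belong to $|\Omega^\times|$.
* *Dwork's transfer.* An equation on the closed unit disk which is solvable at the Gauss point is trivial on the open unit disk.

## 2. Moduli spaces and statement of main result

Let $B=\mathbb P^1-\{0,1,\infty\}$ and $\Sigma_t=\{0,1,t,\infty\}$. Let $\pi:E_t\to\mathbb P^1$ be the curve $y^2=x(x-1)(x-t)$. Fix $\theta=(\theta_a)_{a\in\Sigma_t}\in\mathbb Z_p^4$.

### 2.1. The two foliated spaces

A *$\theta$-equation* is a rank two connection on $\mathbb P^1-\Sigma_t$ with regular singularities, whose exponents at $a$ are $\frac14\pm\frac{\theta_a}2$ modulo $\mathbb Z$. Its determinant is $\mathcal E(y)$. Tensoring by $\mathcal E(y^{-1/2})$ gives the usual trace-free normalization and does not change the radii.

For each $a$ we fix representatives of the two exponents which do not differ by a non-zero integer. We identify a $\theta$-equation with the corresponding logarithmic extension to $\mathbb P^1$.

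Let $\mathcal M_\theta\to B$ be the moduli space of irreducible $\theta$-equations with non-scalar residues. It is smooth of relative dimension two. It carries a foliation transverse to the fibers, whose leaves are the families extending locally to integrable logarithmic connections. Up to Schlesinger transformations, $\mathcal M_\theta$ is an invariant Zariski open subset of Okamoto's phase space of $P_{VI}(\theta)$ [IIS06].

Let $P\to B$ be the group scheme of line bundles with connection on $E_t$, that is, the universal vector extension of $E_t$ [MM74]. It is foliated in the same way. For $L\in P$, the direct image $\pi_*L$ is a $(\frac12,\frac12,\frac12,\frac12)$-equation.

### 2.2. The radius

The skeleton $\Gamma$ of $\mathbb P^1-\Sigma_t$ consists of four half-lines, called *legs*, attached to a *core*, which is a point or a segment. For a $\theta$-equation $M$ and for $L\in P$ we set
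$$\mathcal R(M)=\inf_{\xi\in\Gamma}\mathcal R_1(\xi,M),\qquad \mathcal R(L)=\mathcal R(\pi_*L).$$
These are functions on $\mathcal M_\theta^{\rm an}$ and $P^{\rm an}$. We call $M$ *non-solvable* if $\mathcal R(M)<1$.

Put $x_a=x-a$ for finite $a$, and $x_\infty=1/x$. Let $\Delta_a$ be the connected component of $\mathbb P^1$ minus the core which contains $a$. It is an open disk with coordinate $x_a$, and $\pi^{-1}(\Delta_a)$ is a disk with coordinate $z=\sqrt{x_a}$.

For $R<1$, let $D_a(R)\subset\Delta_a$ be the closed disk centered at $a$ whose radius is $R^2$ times that of $\Delta_a$. Put
$$U(R)=\mathbb P^1-\bigcup_aD_a(R).$$

### 2.3. Statements

**Theorem 2.1.** *The sets $P^{\rm ns}\subset P^{\rm an}$ and $\mathcal M^{\rm ns}_\theta\subset\mathcal M_\theta^{\rm an}$ are open. There is an isomorphism $\Phi_\theta:P^{\rm ns}/\pm1\to\mathcal M_\theta^{\rm ns}$ over $B^{\rm an}$ with the following properties.*

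1. *If $R=\mathcal R(L)$, then $\Phi_\theta(L)$ is the unique $\theta$-equation isomorphic to $\pi_*L$ over $U(R)$. In particular $\mathcal R(\Phi_\theta(L))=R$.*
2. *$\Phi_\theta$ carries the foliation of $P$ to that of $\mathcal M_\theta$.*

Let $M\in\mathcal M_\theta(K)$ lie over $t_0$, with $|t_0|=|t_0-1|=1$. Let $\varrho(M)$ be the largest $r\le1$ such that the germ of leaf through $M$ extends to a section of $\mathcal M^{\rm an}_\theta$ over the open disk $D^-(t_0,r)$.

**Theorem 2.2.** *Write $R=\mathcal R(M)$ and $\varrho=\varrho(M)$.*

1. *If $E_{t_0}$ is ordinary, then $\varrho=R$.*
2. *In general $\omega^{1/p}\varrho^{\,1+1/p}\le R\le\varrho$.*
3. *One has $\varrho=1$ if and only if $R=1$.*

## 3. The convergence polygon of a non-solvable equation

In this section $M$ is a $\theta$-equation over $\Omega$, not assumed irreducible.

**Lemma 3.1.** *Let $\xi\in\Gamma$ and assume $R:=\mathcal R_1(\xi,M)<1$. Then the radii of $M$ at $\xi$ are $(R,R)$, and those of $\operatorname{ad}M$ are $(R,R,1)$.*

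*Proof.* After a twist we may assume $\det M$ trivial. If $M\otimes\mathscr H(\xi)$ is reducible, its two factors are dual to each other. The two radii are therefore equal in all cases.

We next show that the radii of $\operatorname{ad}M$ are $(R,R,R')$ with $R'>R$. Extend $\Omega$, and move from $\xi$ to a point of type 2 of its generic disk, with relative radius $\rho\in\,]R,1[$. The spectral radii become $\min(1,\mathcal R_i/\rho)$. We may thus assume that $\xi$ is the Gauss point and that $R$ is none of the numbers $\omega^{1/p^k}$, $k\geq 0$.

By uniqueness, Frobenius antecedents commute with $\det$ and $\operatorname{ad}$. Taking them repeatedly, we reduce to the case $R<\omega$.

In a cyclic basis $M$ is given by an operator $\partial^2+g_1\partial+g_2$. Here $|g_1|\le1$, because $g_1$ is a logarithmic derivative. By Young's theorem $|g_2|=\mu^2$, with $\mu=\omega/R>1$. A rank one twist changes the operator into $\partial^2-q$, where
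$$q=g_1^2/4+g_1'/2-g_2 .$$
Hence $\operatorname{ad}M$ is given by $\partial^3-4q\partial-2q'$. Since $|q'|\le|q|=\mu^2$, two of its radii equal $R$ and the third is at least $\omega$.

Finally, at the original point $\xi$, the radius $R'$ belongs to a unique Jordan–Hölder factor of $\operatorname{ad}M$, which has rank one. As $\operatorname{ad}M$ is self-dual, so is this factor. Its square is then trivial, so $R'=1$. $\square$

**Proposition 3.2** (Shape of the polygon). *Assume $R:=\mathcal R(M)<1$. At a point $\xi\in\Gamma$ at distance $d$ from the core,*
$$\mathcal R_1(\xi,M)=\mathcal R_2(\xi,M)=\min(1,Re^{d/2}).\tag{3.1}$$
*At every point of $U(R)$, the radii of $\operatorname{ad}M$ satisfy $\mathcal R_2<\mathcal R_3=1$.*

*Proof.* Let $h=\log H_2(-,M)\le0$ on $\Gamma$. We first check that $h$ vanishes near each $a\in\Sigma_t$.

Write the equation near $a$ as $x_aY'=A(x_a)Y$. Let $N_n(\rho)$ be the operator norm of $x_a^n\nabla^n$ at $|x_a|=\rho$. As $\rho\to0$, it tends to the corresponding norm $N_n$ for the constant matrix $A(0)$, which does not depend on $\rho$. The eigenvalues of $A(0)$ lie in $\mathbb Z_p$, so the constant equation is solvable and $N_n^{1/n}\to\omega$.

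Since $\mathcal R_1\ge\omega N_n(\rho)^{-1/n}$ for every $n$, the function $h$ tends to $0$ along the leg. It is concave with integer slopes, so it is eventually zero.

Let $W$ be a connected component of $\{h<0\}$. It is a bounded open tree, and its number of ends is
$$e=2+\sum_{\xi\in W}(N(\xi)-2)\le4 .$$
The function $h$ reaches $0$ at these ends with integer slopes $s_1,\dots,s_e\ge1$.

For $\xi\in W$, let $n(\xi)$ be the sum of the slopes $\partial_bH_2(\xi)$ in the directions leaving $\Gamma$. By Lemma 3.1, Theorem 1.1(2) applies with $i=2$, so $n(\xi)\ge0$. Summing its formula over $W$, the slopes along $\Gamma$ telescope, and we get
$$e\;\le\;\sum_js_j\;=\;2(e-2)-\sum_{\xi\in W}n(\xi).$$
This forces $e=4$, all $s_j=1$, and all $n(\xi)=0$.

Thus $W$ contains the core, and it is the only component. Moreover $h$ is affine on each edge of $W$, with slope $1$ on the legs. If the core is a segment, the slopes at each of its extremities add up to $2$, so $h$ is constant on it. This proves (3.1).

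By Lemma 3.1, $H_2(-,\operatorname{ad}M)=H_2(-,M)$ on $W$. Apply Theorem 1.1(2) to $\operatorname{ad}M$ with $i=2$. The slopes in the directions leaving $\Gamma$ are non-negative and add up to $0$, so they all vanish. On each disk attached to $W$, the first two radii of $\operatorname{ad}M$ are therefore constant and the third equals $1$. The union of $W$ and of these disks is $U(R)$. $\square$

A rank one equation has integer slopes, whereas (3.1) has slope $1/2$. So a non-solvable $M$ is irreducible, even over the annulus $\Delta_a-D_a(R)$.

**Proposition 3.3.** *Assume that $\Omega$ is spherically complete and that $R:=\mathcal R(M)<1$. There exists $L\in P(\Omega)$ with $M\cong\pi_*L$ over $U(R)$. For each $a$ there is moreover $c_a\in\Omega^\times$ such that $D_a(R)=\{|c_a^2x_a|\le\omega^2\}$ and $L\cong\mathcal E(e^{c_az})$ on a neighborhood of $\pi^{-1}(D_a(R))$.*

*Proof.* Write $U=U(R)$. Proposition 3.2 and Theorem 1.2 give a sub-equation $\mathcal C\subset\operatorname{ad}M|_U$ of rank one and radius $1$. The determinant defines a horizontal map $\mathcal C^{\otimes2}\to\mathcal O$, which is either zero or an isomorphism.

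Suppose it is zero. Then $\mathcal C$ consists of nilpotent endomorphisms, whose kernel is a sub-equation of rank one of $M|_U$. This contradicts irreducibility.

So it is an isomorphism, and $\mathcal O\oplus\mathcal C\subset\operatorname{End}M$ is the algebra of an étale double cover $\widetilde U\to U$. This algebra is stable under the connection, and $M|_U$ is an invertible module over it. Hence $M|_U$ is the direct image of a rank one equation $L$ on $\widetilde U$.

By irreducibility the cover does not split over $\Delta_a-D_a(R)$. By Kummer theory it is given there by $z^2=x_a$. We extend it over $\Delta_a$ by the same equation. By GAGA we obtain a double cover of $\mathbb P^1$ branched exactly at $\Sigma_t$, which is $E_t$.

Let $\rho_a^2$ be the radius of $D_a(R)$. Over the annulus $\pi^{-1}(\Delta_a-D_a(R))$, the bundle $L$ is free because $\Omega$ is spherically complete. By (3.1) its radius at $|z|=\rho$ is $\rho_a/\rho$. Theorem 1.3 gives $L\cong\mathcal E(z^\gamma e^{c_az})$ on an annulus $\rho_a<|z|<\rho_a'$, with $|c_a|=\omega/\rho_a$.

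The direct image of this equation has determinant $\mathcal E(x_a^{\gamma+1/2})$, while $\det M\cong\mathcal E(x_a^{1/2})$ there. So $\gamma\in\mathbb Z$, and we may take $\gamma=0$. We glue $L$ to $\mathcal E(e^{c_az})$ on the disk $|z|<\rho'_a$ and apply GAGA. $\square$

## 4. Bessel equations

For $\nu\in\mathbb Z_p$, let $\mathcal B_\nu$ be the following equation on $\mathbb G_m$:
$$x\frac{dY}{dx}=\frac12\begin{pmatrix}0&1\\x+\nu^2-\frac14&1\end{pmatrix}Y.$$
Its exponents at $0$ are $\frac14\pm\frac\nu2$. We extend it at $0$ as in Section 2.1.

With $x=z^2$ and $Y=(f,zf')^t$, the equation reads $f''=\bigl(1+(\nu^2-\frac14)z^{-2}\bigr)f$. In particular $\mathcal B_{1/2}$ is the direct image of $\mathcal E(e^z)$.

**Lemma 4.1.** *There is an isomorphism $G_\nu:\mathcal B_{1/2}\to\mathcal B_\nu$ over $\{|x|>\omega^2\}$, meromorphic at $\infty$.*

*Proof.* The scalar equation has the formal solutions $e^{\pm z}F(\pm z)$, where
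$$F(z)=\sum_{n\ge0}\frac{(\frac12-\nu)_n(\frac12+\nu)_n}{2^n\,n!}\,z^{-n}.$$
Since $\frac12\pm\nu\in\mathbb Z_p$, the $n$-th coefficient has absolute value at most $|n!|$. So $F$ converges for $|z|>\omega$.

Let $Y_\nu$ be the corresponding solution matrix. Its determinant is $-2z$. In $G_\nu=Y_\nu Y_{1/2}^{-1}$ the exponentials cancel. This matrix is even in $z$ and has determinant $1$. $\square$

**Lemma 4.2** (Rigidity). *Let $r>\omega^2$. Let $M$ be a rank two connection on $\{|x|<r\}$, with a logarithmic pole at $0$ and the same exponents as $\mathcal B_\nu$. Every isomorphism $\phi:M\to\mathcal B_\nu$ over the annulus $\{\omega^2<|x|<r\}$ extends to an isomorphism over the disk. Moreover the residue of $\mathcal B_\nu$ is not scalar.*

*Proof.* Use $\phi$ to glue $M$ to the restriction of $\mathcal B_\nu$ to $\{|x|>\omega^2\}\cup\{\infty\}$. By GAGA, $M$ becomes an algebraic connection on $\mathbb A^1$, logarithmic at $0$ and isomorphic to $\mathcal B_\nu$ near $\infty$.

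Let $V$ be the $\Omega[x]$-module of sections of $\operatorname{Hom}(M,\mathcal B_\nu)$, and let $\vartheta=\nabla(x\,d/dx)$. Over $\{|x|>\omega^2\}$, Lemma 4.1 identifies this connection with the direct image of $\mathcal O\oplus\mathcal E(e^{2z})$. Its irregularity at $\infty$ is therefore $1$. Its horizontal sections on the annulus form a line, because $e^{2z}$ diverges for $|z|>\omega$.

By Deligne's index formula [Del70, II.6], $\vartheta$ has index $-1$ on $V[1/x]$. No eigenvalue of its residue is a non-zero integer, so $\vartheta$ is bijective on $V[1/x]/V$. Hence it has index $-1$ on $V$.

The cokernel of $\vartheta$ on $V$ surjects onto its cokernel on $V/xV$. The dimension of the latter is that of the space of intertwiners between the two residues. This is at least $2$, since these $2\times2$ matrices have the same characteristic polynomial.

It follows that $\vartheta$ has a non-zero kernel on $V$. An element of this kernel restricts to a multiple of $\phi$, so $\phi$ extends to the disk. Its determinant is a non-zero horizontal section of a connection without poles, hence is invertible.

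Finally take $M=\mathcal B_\nu$. If the residue were scalar, the cokernel on $V/xV$ would have dimension $4$. The kernel on $V$ would then have dimension at least $3$, which is impossible. $\square$

**Corollary 4.3.** *Let $M$ and $M'$ be $\theta$-equations over $\Omega$, with the same $t$ and the same radius $R<1$. If they are isomorphic over $U(R)$, they are isomorphic.*

*Proof.* We may assume $\Omega$ spherically complete. By Proposition 3.3 and Lemma 4.1, on a thin annulus around $D_a(R)$ the equation $M$ is isomorphic to the pull-back of $\mathcal B_{\theta_a}$ by $c_a^2x_a$. So is $M'$, through the given isomorphism. By Lemma 4.2, both identifications extend over $D_a(R)$. The given isomorphism thus extends to $\mathbb P^1$, and it is algebraic by GAGA. $\square$

## 5. Proof of the main Theorem 2.1

### 5.1. Local construction

Let $s\in P^{\rm ns}$, and let $L_s$ be the corresponding connection over the completed algebraic closure of $\mathscr H(s)$. Let $\rho_a^2$ be the radius of $D_a(\mathcal R(L_s))$.

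The bundle $L_s$ is free on the closed sub-disks of $\pi^{-1}(\Delta_a)$. Apply (3.1) to $\pi_*L_s$, and then Theorem 1.3. We obtain $c_a$, with $|c_a|=\omega/\rho_a$, such that $L_s\otimes\mathcal E(e^{-c_az})$ is solvable at some radius greater than $\rho_a$. By Dwork's transfer it is trivial on a disk $\{|z|\le r_a\}$ with $r_a>\rho_a$.

This property survives a small change of $c_a$. We may therefore assume that the $c_a$ are invertible functions on an étale neighborhood $S$ of $s$ [Ber93, Thm. 3.4.1], over which the four coordinates $z$ are also defined. We still write $s$ for the chosen point of $S$, and $L$ for the universal relative connection on $E_S$.

Approximate a horizontal generator of $L_s\otimes\mathcal E(e^{-c_az})$ by a section defined over a neighborhood of $s$. After shrinking $S$, this section generates $L\otimes\mathcal E(e^{-c_az})$ on $S\times\{|z|\le r_a\}$, and its connection form $g\,dz$ is as small as we wish.

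Fix $r'_a\in\,]\rho_a,r_a[$. For $g$ small enough, $\exp(\int_0^zg\,dz)$ converges on $S\times\{|z|<r_a'\}$. Hence
$$L\cong\mathcal E(e^{c_az})\quad\text{over }S\times\{|z|<r'_a\}.\tag{5.1}$$

Shrink $S$ so that $\omega/|c_a|<r'_a$ on it, and so that $\{|x_a|\le r_a^2\}\subset\Delta_a$ in every fiber. By (5.1), all points of $S$ are non-solvable, and their disks $D_a$ are $\{|c_a^2x_a|\le\omega^2\}$. Since étale maps are open, $P^{\rm ns}$ is open.

Now glue the following relative connections on $\mathbb P^1_S$:

* $\pi_*L$, on the complement of the four sets $\{|c_a^2x_a|\le\omega^2\}$;
* the pull-back of $\mathcal B_{\theta_a}$ by $c_a^2x_a$, on $\{|x_a|<r_a'^2\}$.

On the overlaps we use (5.1) and $G_{\theta_a}(c_a^2x_a)$.

By relative GAGA [Köp74], the result is algebraic over the affinoid domains of $S$. Its fibers are $\theta$-equations which agree with $\pi_*L$ near the core. They are therefore non-solvable with the same radius, hence irreducible. Their residues are non-scalar by Lemma 4.2. We obtain a morphism $S\to\mathcal M_\theta^{\rm an}$.

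By Corollary 4.3, its value at a geometric point is characterized by property 1 of the theorem. The sources are reduced and the target is separated, so these morphisms agree on fiber products. They descend to a morphism $\Phi_\theta:P^{\rm ns}\to\mathcal M^{\rm an}_\theta$.

### 5.2. Bijectivity

The elliptic involution exchanges $L$ and $L^{-1}$, so $\Phi_\theta(L)=\Phi_\theta(L^{-1})$. Points killed by $2$ are solvable. Hence $\pm1$ acts freely on $P^{\rm ns}$, and the quotient is smooth.

Suppose $\Phi_\theta(L)=\Phi_\theta(L')$ over some $\Omega$. Then $L$ and $L'$ have the same radius $R$, and $\pi_*L\cong\pi_*L'$ over $U(R)$. Corollary 4.3, applied with all parameters equal to $\frac12$, gives $\pi_*L\cong\pi_*L'$. Pulling back, we get $L\oplus L^{-1}\cong L'\oplus L'^{-1}$ outside the ramification points. Thus $L'\cong L^{\pm1}$, and $\Phi_\theta$ is injective on the $\Omega$-points of $P^{\rm ns}/\pm1$ for every $\Omega$.

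Source and target are smooth of dimension three and without boundary. So $\Phi_\theta$ is locally finite [Ber93, Cor. 3.1.10], hence flat. Its degree is one, since the characteristic is zero. Being injective, it is an open immersion.

By Proposition 3.3 and Corollary 4.3 its image is $\mathcal M_\theta^{\rm ns}$, which is therefore open.

### 5.3. The foliations

It suffices to compare the foliations at $K$-points. At such a point the $c_a$ can be taken constant. Let $T$ be a small disk in the leaf through it, so that $L$ carries an integrable connection over $T$.

Let $v$ be the generator of $L\otimes\mathcal E(e^{-c_az})$ given by (5.1). Then $\nabla v=g\,dt\otimes v$, and integrability shows that $g$ does not depend on $z$. After shrinking $T$ and rescaling $v$ by a function of $t$, we have $\nabla v=0$.

The two kinds of pieces glued in Section 5.1 are now integrable logarithmic connections, and the gluing maps are horizontal. The glued family is isomonodromic, so $\Phi_\theta(T)$ lies in a leaf. $\square$

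### 5.4. Finitely branched solutions

**Corollary 5.1.** *Let $n$ be a multiple of $p$, and let $Y_n\subset P$ be the curve of points of exact order $n$. Let $\Delta\subset B^{\rm an}$ be a supersingular residue disk. For every $\theta\in\mathbb Z_p^4$, the map $\Phi_\theta$ defines a solution of $P_{VI}(\theta)$ on the whole finite étale cover $(Y_n/\pm1)\times_B\Delta$ of $\Delta$.*

*Proof.* Since $Y_n$ is a union of leaves, we need only check that its points over $\Delta$ are non-solvable. If one of them were solvable, so would be its power of order $p$. That power defines an isogeny $E'\to E_t$ of degree $p$, which would then split over the residue disk of the origin. This is impossible, since the reduction of the isogeny is inseparable. $\square$

By contrast, $P_{VI}(\theta)$ has no algebraic solution for general $\theta$ [LT14].

## 6. The radius of a Painlevé transcendent

We now prove Theorem 2.2. Put $\tau=t-t_0$. The core is the Gauss point.

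### 6.1. Reduction to rank one

**Lemma 6.1.** *The leaf through $M$ is defined over $D^-(t_0,R)$, and $\mathcal R$ is constant on it.*

*Proof.* Let $r<R$. For $\sigma\in\,]r,1[$ close to $1$, the Taylor solutions of $M$ at all points of the annulus $\{\sigma<|x-t_0|<1\}$ converge with radius at least $r$.

Over $\{|\tau|<r\}$, take the constant family $M$ on $\{|x-t_0|>\sigma\}$, and the pull-back of $M$ by $x-\tau$ on $\{|x-t_0|<1\}$. Both are integrable. The Taylor series glues them horizontally along the annulus.

This gives an isomonodromic family of $\theta$-equations, with non-scalar residues, equal to $M$ near the Gauss point. A sub-equation of a fiber would be carried back to a sub-equation of $M$ by the same gluing, so all fibers are irreducible. $\square$

Thus $R\le\varrho$, and Theorem 2.2 holds when $R=1$.

Assume $R<1$. The leaf over $D^-(t_0,\varrho)$ contains no solvable point. Indeed, after extension of scalars, Lemma 6.1 applied at such a point would make $M$ solvable.

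By Theorem 2.1 the leaf comes from a leaf of $P^{\rm ns}/\pm1$. It lifts to $P$, because double covers of a disk split. Theorem 2.2 now follows from the next proposition.

**Proposition 6.2.** *Let $L\in P(K)$ lie over $t_0$, and let $R=\mathcal R(L)$. Assume that the leaf through $L$ is defined over $D^-(t_0,r)$, with $r\le1$.*

1. *If $E_{t_0}$ is ordinary, then $R\ge r$.*
2. *In general $R\ge\omega^{1/p}r^{1+1/p}$.*
3. *If $r=1$, then $R=1$.*

### 6.2. Proof of Proposition 6.2

Let $A=\mathcal O_K[[\tau]]$ and $\eta=dx/2y$. Let $T=-x/y$ be the parameter of the formal group of $E_t$, and write its logarithm as
$$\ell_t(T)=\sum_{n\ge1}\ell_n(t)\,T^n/n,\qquad \ell_n\in\mathbb Z[t],\quad\ell_1=1 .$$
The polynomial $\mathrm{Ha}:=\ell_p$ lifts the Hasse invariant. Its zeros modulo $p$ are simple, by Igusa's theorem.

The connection $L$ is invariant under translations. So $R$ is the radius of convergence in $T$, truncated at $1$, of its solution at the origin.

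The group $P$ is an extension of $E$ by $\mathbb G_a\eta$, defined over $A$, with Lie algebra $H^1_{\rm dR}$ [MM74]. A section $\lambda$ of $P$ has a covariant derivative $\nabla\lambda\in H^1_{\rm dR}$. It is additive in $\lambda$, it is integral on $P(A)$, and it vanishes exactly on leaves. Through the exponential map it is the Gauss–Manin connection. The Kodaira–Spencer map of the Legendre family is an isomorphism over $A$.

**Reduction to a trivial bundle.** Let $b_0\in E_{t_0}(\mathcal O_K)$ be the line bundle underlying $L$. Choose points $b_n$ with $pb_{n+1}=b_n$, and lift them to $\lambda_n\in P(A)$.

On the kernel of $P(A)\to E_{t_0}(\mathcal O_K)$, multiplication by $p^n$ tends uniformly to $0$ in the $(p,\tau)$-adic topology. Hence $p^n\lambda_n$ converges to a section $\lambda$, which lies in $p^nP(A)$ for all $n$. In particular $\nabla\lambda=0$.

An integral connection has radius at least $\omega$, and its $p^n$-th power is its pull-back by $[p^n]$. Since $|[p](T)|\le\max(|pT|,|T|^p)$, the point $\lambda(0)$ is solvable.

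Subtracting $\lambda$ changes neither $R$ nor the hypothesis. We may therefore assume that $L$ is the trivial bundle with solution $\exp(\alpha\ell_{t_0})$, for some $\alpha\in K$.

**The equation of the leaf.** Let $w$ be the projection of the leaf to $E$. At each point of the disk, its reduction is a point of the reduction of $E_{t_0}$ with values in the residue field $\widetilde K$ or in a rational function field over $\widetilde K$. It is thus a closed point.

The preimages of closed points are open and the disk is connected, so $w$ stays in the formal group. In the parameter $T$ we get $w=\sum_{n\ge1}w_n\tau^n$, with $|w_n|\le r^{-n}$. Horizontality gives
$$\ell_t(w(\tau))=\alpha\,u(\tau).\tag{6.1}$$
Here $u$ is, up to sign, the component in $\operatorname{Lie}E$ of the horizontal section of $H^1_{\rm dR}$ equal to $\eta$ at $t_0$. We have $u=\sum_{n\ge1}u_n\tau^n/n!$, where the $u_n$ are universal elements of $\mathbb Z_{(p)}[t_0,1/t_0(t_0-1)]$, and $\kappa:=u_1$ is a unit. In particular $w_1=\alpha\kappa$ and $|\alpha|\le1/r$.

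**Proof of 1.** Serre–Tate theory [Kat81] provides an isomorphism $V\in1+TA[[T]]$ from the formal group to $\widehat{\mathbb G}_m$, a unit $F\in A$, and $Q\in1+\tau A^\times$, such that
$$\ell_t=F\log V,\qquad u=F(0)\,F\log Q .$$
Up to inversion, $Q$ is the Serre–Tate parameter divided by its value at $t_0$.

Put $\beta=\alpha F(0)$. Then (6.1) reads $V(w)=Q^\beta$. Since $Q-1$ is a coordinate on the unit disk, the series $(1+X)^\beta$ converges for $|X|<r$. As $\exp(\alpha\ell_{t_0})=V^\beta$ at $\tau=0$, we get $R\ge r$.

**Proof of 2.** Put $\varepsilon=|p|\,r^{-p-1}$. Modulo $\tau^{p+2}$, and up to coefficients of absolute value at most $\varepsilon$, we have
$$p\,\ell_t(w)\equiv\mathrm{Ha}(t)\,w_1^p\,\tau^p.\tag{6.2}$$
We claim that
$$p\,u\equiv\kappa^p\,\mathrm{Ha}(t_0)\,\mathrm{Ha}(t)\,\tau^p\pmod{p,\ \tau^{p+2}}.\tag{6.3}$$

The coefficients of both sides up to order $p+1$ lie in $\mathbb Z_{(p)}[t_0,1/t_0(t_0-1)]$. It therefore suffices to check (6.3) when $t_0$ is ordinary.

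In that case take $\alpha_0=1/F(0)$. The corresponding solution of (6.1) is $V^{-1}(Q)$, which is integral. So (6.2) gives $\alpha_0pu\equiv\mathrm{Ha}(t)\alpha_0^p\kappa^p\tau^p$. Comparing the coefficients of $T^p$ in $\alpha_0\ell_{t_0}=\log V$ gives $\alpha_0^{p-1}\equiv\mathrm{Ha}(t_0)$ modulo $p$. This proves (6.3).

Return to an arbitrary $t_0$, and set $\psi=\alpha^p-\mathrm{Ha}(t_0)\alpha$. By (6.1), (6.2) and (6.3), both $\psi\,\mathrm{Ha}(t_0)$ and $\psi\,\mathrm{Ha}'(t_0)$ have absolute value at most $\varepsilon$. One of $\mathrm{Ha}(t_0)$, $\mathrm{Ha}'(t_0)$ is a unit, so $|\psi|\le\varepsilon$.

Consider $\nabla=d/dx-\alpha/2y$ above the Gauss point. If $|\alpha|>1$, then $|\nabla^p|\le|\alpha|^p=|\psi|$. If $|\alpha|\le1$, the formula for the $p$-curvature gives $\nabla^p\equiv-\psi\,(2y)^{-p}$ modulo $p$. In both cases $|\nabla^p|\le\varepsilon$, whence
$$R\ge\omega\,\varepsilon^{-1/p}=\omega^{1/p}r^{1+1/p}.$$

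**Proof of 3.** Now $w\in A$. Lift it to $\lambda'\in P(A)$. The leaf is $\lambda'+g\eta$ for some function $g$ on the unit disk. In the equation $\nabla(\lambda'+g\eta)=0$, take the component in $\operatorname{Lie}E$. Since the Kodaira–Spencer map is an isomorphism, we find $g\in A$. So the leaf is a point of $P(A)$.

Trivialize its line bundle over $A[[T]]$. Its solution at the origin is then a series $\sum e_nT^n$ with $e_n\in A[1/p]$.

The Gauss norm on $A$ is multiplicative, so it defines an isometric embedding of $A$ into some $\Omega$. The image $t_1$ of $t$ has transcendental reduction, so $E_{t_1}$ is ordinary.

The Taylor map $f\mapsto\sum f^{(n)}\sigma^n/n!$ is a ring homomorphism $A\to\mathcal O_\Omega[[\sigma]]$ commuting with the derivations. It turns our leaf into a leaf defined over the whole residue disk of $t_1$.

By part 1, the series $\sum e_nT^n$ has radius at least $1$ for the Gauss norm. Since $|e_n(0)|\le|e_n|$, we conclude that $R=1$. $\square$

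### 6.3. $G$-connections

Let $k$ be a number field, $\theta\in\mathbb Q^4$ and $M\in\mathcal M_\theta(k)$. Theorem 2.2 applies at all but finitely many finite places $v$, and the products below are taken over those places. Recall that $M$ is a *$G$-connection* if $\prod_v\mathcal R_v(M)>0$ [And89, Ch. IV].

**Corollary 6.3.** *$M$ is a $G$-connection if and only if $\prod_v\varrho_v(M)>0$.*

*Moreover, let $q\in k[[t-t_0]]$ be the solution of $P_{VI}$ attached to $M$, and assume $q(t_0)\notin\Sigma_{t_0}$. If the coefficients of $q$ lie in $\mathcal O_k[1/n]$ for some $n$, then $\mathcal R_v(M)=1$ for almost all $v$.*

*Proof.* Theorem 2.2(2) gives
$$\log\frac1{\varrho_v}\;\le\;\log\frac1{\mathcal R_v}\;\le\;\frac43\log\frac1{\varrho_v}+\frac{\log(1/|p|_v)}{p(p-1)},$$
and the last term is summable over $v$. This proves the first assertion.

For the second, $q$, $q-1$ and $q-t$ are units on the $v$-adic unit disk for almost all $v$. The leaf then stays in the chart with coordinates $(t,q,q')$. So $\varrho_v=1$, and Theorem 2.2(3) applies. $\square$

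## 7. Notes

Describing a connection by a rank one connection on a spectral cover is an established idea. It was carried out over formal power series in a small parameter by Arinkin [Ari04], and in characteristic $p$ by Bezrukavnikov and Braverman [BB07]. Over $\mathbb C$ it is the abelianization of Gaiotto, Moore and Neitzke, which depends on a Stokes graph (see [Nik19]). Here no parameter is small and no graph is chosen: the convergence polygon determines the cover and the four disks.

The convergence in Lemma 4.1 goes back to Dwork's study of the Bessel equation [Dwo74]. The proof of Lemma 4.2 combines an extension in the style of Katz and Gabber with Katz's index argument for rigidity [Kat90]. The surgery of Section 5.1 resembles Raynaud's auxiliary covers, which Bouw and Wewers used to relate the bad reduction of four-point covers to modular curves [BW04]. Lemma 6.1 is the usual Taylor isomorphism, studied for non-solvable equations in [Pul17]. The limit $\lim p^n\lambda_n$ of Section 6.2 is the standard lifting device of Serre–Tate theory [Kat81].

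In characteristic $p$, first integrals of the Painlevé equations are constructed in [JLR26], and the $p$-curvature of isomonodromy foliations is studied in [LL25], [LL26]. Lam and Litt conjecture that a solution with coefficients in $\mathcal O_k[1/n]$ is algebraic, and they prove it for Picard–Fuchs initial conditions [LL25]. Corollary 6.3 shows that, for rational $\theta$ and irreducible $M$, the initial condition of such a solution is a $G$-connection. It does not prove their conjecture. The arithmetic Painlevé equations of Buium and Manin [BM13] involve a $p$-derivation and are different objects.
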